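# Root-$n$ Inference on Average Treatment Effects without Ultra-Sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the high-dimensional linear-logistic model with an unknown covariate distribution, existing root-$n$ confidence intervals for the average treatment effect need one of the two coefficient vectors to have $o(\sqrt n/\log p)$ nonzero entries. This condition has been proposed as minimal. We show that it can be dropped when treatment does depend on the covariates and the design has some structure. For independent bounded continuous covariates, and for classes of dependent or discrete designs, we allow $n^{1-\delta}/\log p$ nonzero propensity coefficients and fully dense outcome coefficients. For Gaussian covariates with unknown covariance, root-$n$ inference in a confounded study is possible once either vector has $o(n/\log p)$ nonzero entries, and without sparsity when $p=O(n)$. The order $n/\log p$ is sharp, since beyond it no estimator is consistent. In the Gaussian model, crossing $\sqrt n/\log p$ changes only the efficiency bound, which we compute on both sides.

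## 1 Introduction

We observe $n$ independent copies of $(X,W,Y)$, where $X\in\mathbb R^p$ holds covariates, $W\in\{0,1\}$ is a treatment and $Y=Y(W)$. The potential outcomes $Y(0),Y(1)$ are independent of $W$ given $X$, and the target is $\tau=EY(1)-EY(0)$. Write $\mu_w(x)=E[Y(w)\mid X=x]$ and $\pi(x)=P(W=1\mid X=x)=\Lambda(\eta(x))$, where $\Lambda(u)=1/(1+e^{-u})$. The linear-logistic model is
$$
\mu_w(x)=\alpha_w+x'\beta_w,\qquad \eta(x)=\alpha+x'\theta . \tag{1}
$$
Let $s_\theta$ and $s_\beta$ be the numbers of nonzero slopes.

Bradic, Wager and Zhu (2019) showed that root-$n$ inference needs only one of the two vectors to be ultra-sparse, provided the other is moderately sparse. Later work removed the restriction on the denser vector, leaving
$$
\min(s_\theta,s_\beta)=o(\sqrt n/\log p). \tag{2}
$$
Liu, Wang and Wang (2023) propose (2) as the minimal condition. It is far stronger than what consistent estimation requires, and the difficulty of checking it was the motivation for Bradic, Wager and Zhu's work. The underlying question is whether inference can do without it.

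Condition (2) arises because the part of the confounding that cannot be learned behaves like an unmeasured confounder of variance $s\log p/n$. Among treated units, such a confounder shifts the outcome by a multiple of $1-\pi(X)$. If $\pi$ is nearly constant, the shift cannot be told apart from a treatment effect. Otherwise it is a nonlinear term in a linear model, and suitable weights can remove it. We develop this observation into four results.

1. **Non-Gaussian designs** (Theorem 1, Corollary 2). For every $K$ we construct weights whose bias is of order $K+1$ in the error of a pilot estimate. Any polynomial pilot rate then gives root-$n$ inference, and no outcome model is fitted. This covers all designs with independent bounded coordinates having bounded densities, whenever $\|\theta\|_2$ is bounded away from zero.
2. **Gaussian designs** (Theorem 3). Three balancing equations remove the bias exactly, without knowledge of the covariance. The interval is valid whatever the dimension and sparsity. In a confounded study it has length $O(n^{-1/2})$ if $\min(s_\theta,s_\beta)=o(n/\log p)$ or $p=O(n)$.
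3. **Limits** (Theorem 4). Beyond order $n/\log p$, no estimator is consistent. The old barrier returns if either the design structure or the lower bound on $\|\theta\|_2$ is removed.
4. **Efficiency** (Theorem 5). In the Gaussian model, the local minimax variance jumps at $\sqrt n/\log p$ from one explicit finite value to another.

These gains come from functional form. Both models must be correctly specified, whereas some methods that work under (2) tolerate one wrong model. The results are asymptotic, and the constants in Theorem 1 may be large.

### 1.1 Related Work

Double machine learning (Chernozhukov et al., 2018) requires $s_\theta s_\beta=o(n/\log^2p)$. Athey, Imbens and Wager (2018) and Wang and Shah (2024) each need one specified model to be ultra-sparse. Liu, Wang and Wang (2023) handle (2) with a single estimator. The lower bounds behind the belief in (2) concern regression coefficients and average derivatives (Cai and Guo, 2017; Javanmard and Montanari, 2018; Bradic, Chernozhukov, Newey and Zhu, 2025). Our lower bounds use their mixture method. Recent black-box refinements (Gu, Yin, Cai and Fan, 2026) still leave a remainder of second order.

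For Gaussian covariates with $p$ proportional to and larger than $n$, Celentano and Wainwright (2023) prove consistency, and Chen, Liu and Mukherjee (2024) prove root-$n$ normality. Both results use knowledge of the covariance. With unknown covariance, Lu (2026) shows that a regression coefficient cannot be estimated at rate $n^{-1/2}$ in this regime. Theorem 3 shows that the treatment effect in a confounded study can.

Higher-order bias removal appears in Robins, Li, Tchetgen and van der Vaart (2008), Mackey, Syrgkanis and Zadik (2018), and Bonhomme, Jochmans, Newey and Weidner (2026). For a binary treatment without further structure, second-order bias is unavoidable (Jin and Syrgkanis, 2024). We obtain higher orders from the design.

Several ingredients come from work on unmeasured confounding. Identification through a nonlinear selection term is due to Heckman (1979); see Pan and Zhang (2024) for a recent treatment. Our Gaussian estimator is related to the errors-in-variables estimator of Geary (1942). Our anchor covariate resembles the special regressor of Lewbel (2007), and products of centered independent variables serve as instruments in Sun, Liu and Tchetgen Tchetgen (2023). To our knowledge, these ideas have not been used to remove (2).

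## 2 Estimation by Higher-Order Balancing

Split the sample into three folds $I_1,I_2,I_3$ of size $N=n/3$, and write $\hat E_j$ for the average over $I_j$. All pilot estimates are computed on $I_1$.

### 2.1 Weights with Bias of Arbitrary Order

Fix $K\ge1$ and a pilot $\hat\eta$. Put $\hat\pi=\Lambda(\hat\eta)$, $q=e^{-\eta}$ and $\hat q=e^{-\hat\eta}$. Summing a geometric series gives
$$
\frac{\pi}{\hat\pi^{K+1}}=\frac{(1+\hat q)^{K+1}}{1+q}
=\sum_{l=0}^K(1+\hat q)^{K-l}(\hat q-q)^l+\pi(\hat q-q)^{K+1}.
$$
The sum is a polynomial $1+\sum_{1\le i+j\le K}c_{ij}q^i\hat q^j$. For a multiplier $k(x)$, we estimate $EY(1)$ by
$$
\hat E_3\big[\,WY\,k(X)/\hat\pi(X)^{K+1}\big]. \tag{3}
$$
For fixed $k$ and $\hat\eta$, its bias is exactly
$$
E[(k-1)\mu_1]+\sum_{1\le i+j\le K}c_{ij}E[k\,q^i\hat q^j\mu_1]+E[k\,\pi(\hat q-q)^{K+1}\mu_1]. \tag{4}
$$
The last term has order $K+1$. It remains to find a $k$ that acts like $1$ under the covariate law and like $0$ under its tilts by $q,\dots,q^K$. We estimate $EY(0)$ in the same way after replacing $(W,\hat\eta)$ by $(1-W,-\hat\eta)$, and let $\hat\tau$ be the difference.

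**Independent groups.** Suppose $X$ consists of $L=3K(K+2)$ independent groups $X^b$. Label them $b=(m,j,l)$ with $m\le K$, $j\le K+2$ and $l\le3$. Let $\hat\eta=\sum_bT_b$, where $T_b$ is a function of $X^b$. Define
$$
\bar T_b=\hat E_2T_b,\qquad \tilde T_b=\frac{\hat E_2[T_be^{-mT_b}]}{\hat E_2[e^{-mT_b}]},\qquad A_b=\frac{T_b-\bar T_b}{\tilde T_b-\bar T_b},
$$
$$
\hat k=\prod_{m,j}\big(1-A_{(m,j,1)}A_{(m,j,2)}A_{(m,j,3)}\big). \tag{5}
$$
The squared standard error $\hat\sigma^2$ is $N^{-1}$ times the sample variance of the summands of $\hat\tau$.

**One anchor covariate.** Suppose $X=(V,Z)$, where the law of the scalar $V$ given $Z$ is an exponential tilt, by $\omega(Z)$, of an unknown distribution. Let $\hat\eta=\hat a(Z)+\hat\vartheta V$ and $\hat\omega$ be pilots. Let $h(v)$ have entries $v^le^{-m\hat\vartheta v}$ for $0\le m\le K$ and $0\le l\le K+1$. Let $h_0(v)$ be the same vector with the entries for $m\ge1$ set to zero. With $J=e^{-\hat\omega(Z)V}$, define
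$$
\hat H=\hat E_2[Jh(V)h(V)'],\qquad \hat\nu(z)=\hat E_2[Je^{\hat\omega(z)V}h_0(V)],
$$
$$
\hat k(v,z)=e^{-\hat\omega(z)v}\,h(v)'\hat H^{-1}\hat\nu(z). \tag{6}
$$
Here $\hat\sigma^2$ has a second term, namely $N^{-1}$ times the sample variance of $\hat\varphi_j$, $j\in I_2$. The number $\hat\varphi_j$ is the derivative of $\hat\tau$ with respect to the mass that $\hat E_2$ places on observation $j$.

### 2.2 Exact Balancing for Gaussian Covariates

Let $X$ be Gaussian, let (1) hold, and write $1_w=1\{W=w\}$. Let $t$ be any affine function of $X$ with $\rho=\operatorname{Cov}(t,\eta)\ne0$. Define
$$
\xi_2=\operatorname{Cov}(\mu_w,\eta)/\rho,\qquad \xi_1=EY(w)-\xi_2Et,\qquad \xi_3=\operatorname{Cov}(\mu_w-\xi_2t,\,t).
$$
The variable $\mu_w(X)-\xi_1-\xi_2t$ is centered Gaussian and uncorrelated with $\eta$. Gaussian integration by parts therefore gives
$$
E\big[1_w\{\phi(t)(Y-\xi_1-\xi_2t)-\xi_3\dot\phi(t)\}\big]=0 \tag{7}
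$$
whenever $\phi$ and its derivative $\dot\phi$ grow at most exponentially. The identity is exact however poorly $t$ approximates $\eta$.

Take $\phi(t)=(1,t,e^{\lambda t})'$, solve the three linear equations (7) on $I_3$, and estimate $EY(w)$ by $\hat\xi_1+\hat\xi_2\hat E_3t$. Equivalently, use the weights $\hat g(t)$ in the span of $\phi$ that satisfy
$$
\hat E_3[1_w\hat g]=1,\qquad \hat E_3[1_w\hat g\,t]=\hat E_3t,\qquad \hat E_3[1_w\dot{\hat g}]=0. \tag{8}
$$
The first two equations are ordinary covariate balance, and the third removes the remaining bias. Let $\hat\tau$ be the difference between the arms and $\hat\sigma$ its sandwich standard error.

### 2.3 Pilots and Sample Splitting

We fit $(\alpha,\theta)$ by logistic regression, and $(\alpha_w,\beta_w)$ by least squares in arm $w$. Each fit is constrained to the convex set $\{b:\|b\|_1\le R,\ \|b\|_2\le B\}$, where $R\ge1$. This set contains every $s$-sparse vector of norm at most $B$ when $R=B\sqrt s$.

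In Section 2.2 we take $t=d'X$. The candidates for $d$ are $\hat\theta$, $\hat\beta_0$, $\hat\beta_1$ and the sample covariance of $X$ with $W$ on $I_1$, each scaled to unit length. We choose the candidate for which $d'X$ has the largest absolute sample covariance with $W$ on $I_2$. If that covariance is below a constant $\rho_0$, we report the whole real line. Otherwise we report $\hat\tau\pm z_{0.975}\hat\sigma$.

## 3 Formal Results

Throughout, $B\ge1$ is fixed, and $c,C$ are positive constants depending only on $B$ and $K$. We write $\log p$ for $\log\max(p,n)$ and $\|\cdot\|_{\psi_2}$ for the sub-Gaussian norm. Norms of pilot functions are taken over a new observation. Limits hold along every sequence of laws satisfying the assumptions, and hence uniformly.

**Assumption 1 (Outcomes).** $EY(w)^4\le B$ and $\operatorname{Var}(Y(w)\mid X)\ge1/B$.

**Assumption 2 (Groups).** The $L$ groups $X^b$ are independent. The functions $\eta=\sum_b\eta_b(X^b)$ and $\mu_w=\sum_b\mu_{w,b}(X^b)$ are additive. Also $\operatorname{Var}\eta_b\ge1/B$ and $\|\eta_b\|_{\psi_2},\|T_b\|_{\psi_2}\le B$. The pilot error is $r=\sum_b\|T_b-\eta_b\|_{L_{4K+4}}$.

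**Assumption 3 (Anchor).** We have $\eta=a(Z)+\vartheta V$, each $\mu_w(v,z)$ is affine in $v$, and
$$
P(V\in dv\mid Z)\propto e^{\omega(Z)v}F(dv),
$$
where $F$ is an unknown distribution on $[-1,1]$ with density at most $B$. Also $|\vartheta|,|\hat\vartheta|\in[1/B,B]$, and $a,\hat a,\omega,\hat\omega$ have sub-Gaussian norm at most $B$. The pilot error is $r=|\hat\vartheta-\vartheta|+\|\hat a-a\|_{L_{4K+4}}+\|\hat\omega-\omega\|_{L_{4K+4}}$.

The law within each group, and the law of $Z$, are otherwise unrestricted. The anchor is not an instrument, since it may affect the outcome and depend on $Z$.

**Theorem 1.** *Let Assumption 1 hold. Use (5) under Assumption 2, or (6) under Assumption 3. The groups or the anchor may be chosen using $I_1$. If $r^{K+1}=o_P(n^{-1/2})$, then*
$$
(\hat\tau-\tau)/\hat\sigma\Rightarrow N(0,1)\quad\text{and}\quad P(c\le\sqrt n\,\hat\sigma\le C)\to1. \tag{9}
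$$

Call a design *regular* if $\|u'(1,X)\|_{\psi_2}\le B$ and $E[u'(1,X)]^2\ge1/B$ for all unit vectors $u$.

**Corollary 2.** *Let (1) and Assumption 1 hold with a regular design. Suppose that*
$$
\|(\alpha,\theta)\|_2\le B,\qquad \|(\alpha,\theta)\|_1\le R,\qquad R^2\log p=O(n^{1-\delta})
$$
*for some $\delta\in(0,1)$, and take $K=\lfloor2/\delta\rfloor$. Then (9) is attained in each of the following cases.*

*(a) The coordinates of $X$ are independent, lie in $[-1,1]$ and have densities at most $B$, and $\|\theta\|_2\ge1/B$.*

*(b) The coordinates form $L$ known independent groups, on each of which $\theta$ has norm at least $1/B$.*

*(c) A known coordinate $V$ has propensity coefficient at least $1/B$ in absolute value. Its conditional law is as in Assumption 3, with $\omega(z)=z'\gamma$, $\|\gamma\|_1\le R$ and $\|\gamma\|_2\le B$.*

The corollary allows $s_\theta\log p\le n^{1-\delta}$ and places no sparsity condition on $\beta_w$. Case (b) includes discrete covariates. Case (c) includes bounded pairwise Markov random fields, with $\gamma$ the edge weights at $V$. Bradic, Wager and Zhu assume that $\|\theta\|_1$ is bounded. Under that assumption, for these designs and $\log p\le n^{1-\delta}$, both of their sparsity conditions can be deleted.

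**Assumption 4 (Gaussian design).** Model (1) holds and $X$ is Gaussian. We have $\|EX\|_2\le B$, and the eigenvalues of $\Sigma=\operatorname{Cov}X$ lie in $[1/B,B]$. The vectors $(\alpha,\theta)$ and $(\alpha_w,\beta_w)$ have $\ell_2$-norm at most $B$. The errors $\varepsilon_w=Y(w)-\mu_w(X)$ satisfy $\|\varepsilon_w\|_{\psi_2}\le B$ and $\operatorname{Var}(\varepsilon_w\mid X)\ge1/B$.

**Theorem 3.** *There are $\rho_0,\lambda>0$, depending only on $B$, for which the following holds under Assumption 4.*

*(a) Whatever $p$ and the sparsity, the interval of Section 2.3 has asymptotic coverage at least $0.95$.*

*(b) The interval is bounded with probability tending to one, and (9) holds, under any one of these conditions:*

- *(i) $\|\theta\|_2\ge1/B$, $\|(\alpha,\theta)\|_1\le R$ and $R^2\log p=o(n)$;*
- *(ii) for some $w$, $|\beta_w'\Sigma\theta|\ge1/B$, $\|(\alpha_w,\beta_w)\|_1\le R$ and $R^2\log p=o(n)$;*
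- *(iii) $\|\theta\|_2\ge1/B$ and $p\le Bn$.*

The bias of the unadjusted mean in arm $w$ is proportional to $\beta_w'\Sigma\theta$, so we call a study *confounded* when this quantity is bounded away from zero for some $w$. For such studies, sparsity double robustness holds at level $n/\log p$, with the other vector arbitrarily dense. By part (a), sparsity affects only the length of the interval, so its validity does not rest on a sparsity assumption.

**Theorem 4.** *Let $p\ge n^3$, and let $B$ exceed a universal constant. Let $\mathcal P_s$ be the set of laws satisfying Assumption 4 in which $\theta,\beta_0,\beta_1$ are $s$-sparse. Then*
$$
\liminf_{n\to\infty}\ \inf_{\hat\tau}\ \sup_{P\in\mathcal P}P(|\hat\tau-\tau|\ge\Delta)\ge1/2
$$
*in each of the following cases.*

*(a) $s\ge Cn/\log p$, $\mathcal P=\{P\in\mathcal P_s:\beta_1'\Sigma\theta\ge1\}$ and $\Delta=c$.*

*(b) $1\le s\le n/\log p$, $\mathcal P=\mathcal P_s$ and $\Delta=cs\log p/n$.*

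*(c) $2\le s\le n/\log p$ and $\Delta=cs\log p/n$. Here $\mathcal P$ is defined like $\mathcal P_s$, with any regular design allowed, and with the restriction $\|\theta\|_2\ge1$.*

Thus, for confounded Gaussian studies with $p\ge n^3$, root-$n$ inference and consistent estimation have the same sparsity threshold up to order.

We finally determine what ultra-sparsity does buy. Suppose $\operatorname{Var}(\varepsilon_w\mid X)=\sigma_w^2$, and let $\pi_w=P(W=w\mid X)$. For $j=2,3$ define
$$
\mathcal V_j=\operatorname{Var}(\mu_1-\mu_0)+\sum_{w}\sigma_w^2\min_gE[\pi_w\,g(\eta)^2],
$$
where $g$ must satisfy the first $j$ of the constraints
$$
E[\pi_wg]=1,\qquad E[\pi_wg\,\eta]=E\eta,\qquad E[\pi_w(1-\pi_w)g]=0. \tag{10}
$$
The choice $g=1/\pi_w$ satisfies the first two and gives the nonparametric bound of Hahn (1998).

Fix a law $P^0$ in model (1) with $p_0$ nondegenerate Gaussian covariates, $\theta\ne0$, and independent $N(0,\sigma_w^2)$ errors. Append $p-p_0$ independent standard normal covariates with zero coefficients. Fix $\delta_n$ with $n^{-1/4}\ll\delta_n\ll1$. Let $\mathcal N_n$ consist of the Gaussian linear-logistic laws that have the same $\Sigma$, independent Gaussian errors and $s$-sparse slopes, and whose other parameters $(EX,\alpha,\theta,\alpha_w,\beta_w,\sigma_w)$ are within Euclidean distance $\delta_n$ of those of $P^0$.

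**Theorem 5.** *Let $p\ge n^3$, $s\ge2p_0$ and $x>0$. Then*
$$
\inf_{\hat\tau}\sup_{P\in\mathcal N_n}P(\sqrt n\,|\hat\tau-\tau|>x)\to P(|N(0,\mathcal V)|>x),\qquad
\mathcal V=\begin{cases}\mathcal V_2,& s\ll\sqrt n/\log p,\\ \mathcal V_3,&\sqrt n/\log p\ll s\ll n/\log p,\end{cases}
$$
*where $\mathcal V_2<\mathcal V_3<\infty$ are evaluated at $P^0$.*

*Moreover, there is an estimator, computed by convex programs and without $\Sigma$, for which $\sqrt{n/\mathcal V_3}\,(\hat\tau-\tau)\Rightarrow N(0,1)$. This holds under Assumption 4 whenever the errors are homoskedastic, $\|\theta\|_2\ge1/B$, and all three coefficient vectors have $\ell_1$-norm at most $R$ with $R^2\log p=o(n)$.*

# Supplementary Materials

**Notation.** The letter $G$ denotes a standard normal variable independent of everything else. Put $\iota_w=2w-1$ and $\bar\Lambda(x,v)=E\Lambda(x+\sqrt v\,G)$. We have $|\Lambda^{(j)}|\le C_j\Lambda$ and $\partial_v\bar\Lambda=\frac12\partial_x^2\bar\Lambda$. Hence every derivative of $\log\bar\Lambda$ of positive order is bounded on $\mathbb R\times[0,\infty)$.

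## A Proofs

### A.1 Auxiliary results

**Lemma 6.** *Let $\tilde X$ have dimension at most $p+1$, with $\|u'\tilde X\|_{\psi_2}\le B$ and $E(u'\tilde X)^2\ge1/B$ for unit $u$, and let $\log p\le N$. Consider a correctly specified logistic regression on $\tilde X$, or least squares in arm $w$ under Assumption 4. Let the true coefficient $b^*$ satisfy $\|b^*\|_2\le B$.*

*(i) If $\|b^*\|_1\le R$, the fit of Section 2.3 satisfies $\|\hat b-b^*\|_2^2=O_P(R\sqrt{\log p/N})$.*

*(ii) If $b^*$ is $s$-sparse and $s\log p=o(N)$, the fit over $s$-sparse vectors of norm at most $B$ satisfies $\|\hat b-b^*\|_2^2=O_P(s\log p/N)$.*

*Proof.* Put $D=\hat b-b^*$ and $f(x)=\min(x^2,1)$. Let $\Omega=\dot\Lambda(\tilde X'b^*)$ in the logistic case and $\Omega=1_w$ for least squares. Since $\dot\Lambda(u+x)\ge e^{-|x|}\dot\Lambda(u)$, both losses exceed their linearization at $b^*$ by at least $\Omega f(D'\tilde X)/3$. The empirical gradient at $b^*$ is centered with sub-exponential coordinates, so its maximum norm is $O_P(\sqrt{\log p/N})$. Optimality of $\hat b$ gives
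$$
\hat E_1[\Omega f(D'\tilde X)]\le O_P(\sqrt{\log p/N})\,\|D\|_1 .
$$
Symmetrization and the contraction inequality give, for any $R'$,
$$
\sup_{\|u\|_1\le R'}\big|(\hat E_1-E)[\Omega f(u'\tilde X)]\big|=O_P(R'\sqrt{\log p/N}).
$$
For unit $u$, the Paley–Zygmund inequality gives $P(|u'\tilde X|\ge c)\ge c$. Also $E[\Omega\mid\tilde X]$ is at least $\frac14e^{-|S|}$ for a sub-Gaussian variable $S$. Therefore $E[\Omega f(u'\tilde X)]\ge c$. Finally, $\|D\|_2\le2B$ implies
$$
f(D'\tilde X)\ge(2B)^{-2}\|D\|_2^2\,f(D'\tilde X/\|D\|_2).
$$
For (i), apply the uniform bound to $D$ with $R'=2R$. For (ii), apply it to $D/\|D\|_2$ with $R'=\sqrt{2s}$, and use $\|D\|_1\le\sqrt{2s}\|D\|_2$. ∎

The next lemma hides a confounder among many covariates. Let $(O,U)$ be a random pair with $U$ real. Let $\ell(o,\cdot)$ be the density of $U$ given $O=o$ with respect to $N(0,1)$, and put $\chi^2=E(\ell(O,G)-1)^2$. For a unit vector $u\in\mathbb R^{p'}$, let $P_u$ be the law of $(O,Z)$ in which $u'Z=U$ and the component of $Z$ orthogonal to $u$ is independent standard normal. Under $P_\varnothing$, let $Z\sim N(0,I)$ be independent of $O$.

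**Lemma 7.** *Draw $u$ uniformly among vectors with $s$ entries equal to $s^{-1/2}$ and the others zero. Suppose $p'\ge n^3/2$, $s\le n$ and $n\chi^2\le(s\log p')/4$. Then the total variation distance between the mixture of the $P_u^{\otimes n}$ and $P_\varnothing^{\otimes n}$ tends to zero.*

*Proof.* Expand $\ell(o,\cdot)=1+\sum_{j\ge1}a_j(o)H_j$ in orthonormal Hermite polynomials. For two draws $u,\tilde u$,
$$
E_\varnothing[\ell(O,u'Z)\ell(O,\tilde u'Z)]=1+\sum_{j\ge1}(u'\tilde u)^jEa_j^2\le1+\chi^2u'\tilde u .
$$
The overlap $s\,u'\tilde u$ is hypergeometric. Its moment generating function is at most that of $\mathrm{Bin}(s,s/p')$ (Hoeffding, 1963, Theorem 4). So the second moment of the mixture likelihood ratio is at most
$$
\exp\{(s^2/p')e^{n\chi^2/s}\}\le\exp\{n^2p'^{-3/4}\}\to1.\qquad∎
$$

We will use the following bound. Suppose $|\log\ell(o,x)|\le C\zeta(1+x^2+y(o)^2)$, where $y(O)$ is sub-Gaussian. Then $|\ell-1|\le|\log\ell|e^{|\log\ell|}$ gives, for small $\zeta$,
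$$
\chi^2\le C\zeta^2. \tag{11}
$$

**Lemma 8.** *Let $U\sim N(0,1)$ be independent of $X^0$, and let $P(W=1\mid X^0,U)=\Lambda(\eta(X^0)+\zeta U)$. Let*
$$
Y(w)=m_w(X^0)+\lambda_wU+(\sigma_w^2-\lambda_w^2)^{1/2}G,
$$
*with $\sigma_w$ fixed, $|\lambda_w|\le\zeta$ and $\zeta$ small. Put $y=Y-m_W(X^0)$. Given $X^0$, the density of $(W,y)$ at $W=w$ is the $N(0,\sigma_w^2)$ density of $y$ times*
$$
\bar\Lambda\big(\iota_w\eta+\iota_w\zeta\lambda_wy/\sigma_w^2,\ \zeta^2(1-\lambda_w^2/\sigma_w^2)\big). \tag{12}
$$
*Moreover, (11) holds for $O=(X^0,W,Y)$.*

*Proof.* Given $Y(w)-m_w=y$, the law of $U$ is $N(\lambda_wy/\sigma_w^2,\,1-\lambda_w^2/\sigma_w^2)$. This gives (12). The function $\ell(o,x)$ is a product of two ratios. One is $\Lambda(\iota_w\eta+\iota_w\zeta x)$ divided by (12). The other is the density of this normal law with respect to $N(0,1)$. The logarithm of each is bounded in absolute value by $C\zeta(1+x^2+y^2)$. ∎

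### A.2 Proof of Theorem 1

We condition on $I_1$. By passing to subsequences, we may treat the pilots as fixed with $r^{K+1}=o(n^{-1/2})$. The two arms are symmetric, so we bound (4), writing $\mu=\mu_1$.

The multipliers used below have bounded moments of every order. Since $|\hat q-q|\le e^{|\eta|+|\hat\eta|}|\hat\eta-\eta|$, Hölder's inequality bounds the last term of (4) by $Cr^{K+1}$.

**Step 1: bias under Assumption 2.** Let $T=T_b$, and let $T^*$ be an independent copy. Then
$$
-\operatorname{Cov}(T,e^{-mT})\ge\tfrac12E\big[(T-T^*)^2e^{-m|T|-m|T^*|}\big]\ge c,
$$
by Hölder's inequality, sub-Gaussianity and $\operatorname{Var}T\ge c$. So the population versions of $\bar T_b$ and $\tilde T_b$ differ by at least $c$.

Let $r'=O_P(n^{-1/2})$ be the largest sampling error among the $\bar T_b$ and $\tilde T_b$, and condition on $I_2$. With probability tending to one, $\|A_b\|_{\psi_2}\le C$ and $|EA_b|\le Cr'$.

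Write $\mu=\sum_b\mu_b$. By independence, we can center the terms so that $\|\mu_b\|_{L_2}\le C$. Fix a group $b_0$. The expectation $E[\hat k\mu_{b_0}]$ factors over the triples in (5). The triple containing $b_0$ contributes $E\mu_{b_0}+O(r'^2)$, and every other triple contributes $1+O(r'^3)$. Hence $E[(\hat k-1)\mu]=O(r'^2)$.

Next fix $i,j$ with $i+j=m\in\{1,\dots,K\}$. Write $q^i\hat q^j=\prod_bt_b$, where $t_b=e^{-i\eta_b-jT_b}$. Consider a group whose first label is $m$. By the definition of $\tilde T_b$, we have $E[(A_b-1)e^{-mT_b}]=O(r')$, and therefore $E[(A_b-1)t_b]=O(r'+r)$.

The expectation $E[\hat kq^i\hat q^j\mu_{b_0}]$ again factors over triples, and every factor is bounded. A triple with first label $m$ that does not contain $b_0$ contributes
$$
\prod_b Et_b-\prod_b E[A_bt_b]=O(r'+r).
$$
There are at least $K+1$ such triples. Thus (4) is $O(r'^2+(r'+r)^{K+1})=o_P(n^{-1/2})$.

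**Step 2: bias under Assumption 3.** Let $H,\nu,k$ be the population versions of the quantities in (6). Put $S(z)=|a|+|\hat a|+|\omega|+|\hat\omega|$ and $\mathcal Z(z)=\int e^{\omega(z)v}dF$. For any function $f$,
$$
E[Jf(V)]=\int f f_*\,dF,\qquad f_*(v)=E\big[e^{(\omega-\hat\omega)(Z)v}/\mathcal Z(Z)\big].
$$
Jensen's and Hölder's inequalities give $c\le f_*\le C$ and $|f_*^{(l)}|\le Cr^l$ for $l\le K+1$.

A nonzero exponential polynomial has finitely many zeros in $[-1,1]$, so $\int(u'h)^2dF>0$ for each unit vector $u$. This integral is continuous in $(u,\hat\vartheta,F)$, and these range over a compact set when $F$ is given the weak topology. Hence $\lambda_{\min}(H)\ge c$ and $|k|\le Ce^{CS}$.

Define the measure $Q_z(dv)=e^{\hat\omega(z)v}f_*(v)F(dv)$. By construction $\int kh\,dQ_z=\nu(z)$. Equivalently, for every polynomial $f$ of degree at most $K+1$,
$$
\int(k-1)f\,dQ_z=0,\qquad \int ke^{-m\hat\vartheta v}f\,dQ_z=0\quad(1\le m\le K). \tag{13}
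$$
The law of $V$ given $Z=z$ has the following density with respect to $Q_z$:
$$
L_z(v)=\frac{e^{(\omega-\hat\omega)(z)v}}{\mathcal Z(z)f_*(v)}.
$$
Put $\Delta(z)=r+|\omega-\hat\omega|(z)$, and for $0\le i\le K$ let $f_i=e^{i(\hat\eta-\eta)}L_z$. The chain and product rules give $|\partial_v^lf_i|\le Ce^{CS}\Delta^l$ for $l\le K+1$. So $f_i$ is within $Ce^{CS}\Delta^{K+1}$ of its Taylor polynomial of degree $K$ in $v$.

Given $Z=z$, the expectations in the first two terms of (4) are
$$
\int(k-1)\mu f_0\,dQ_z\qquad\text{and}\qquad e^{-m\hat a(z)}\int ke^{-m\hat\vartheta v}\mu f_i\,dQ_z,\quad m=i+j.
$$
Since $\mu$ is affine in $v$, (13) annihilates the Taylor polynomials. Each expression is therefore at most $Ce^{CS}\Delta^{K+1}\sup_v|\mu(v,z)|$ in absolute value.

The conditional law of $V$ dominates $e^{-2|\omega|}F$, and $F$ has variance at least $c$. Hence $\sup_v|\mu(v,z)|\le Ce^{|\omega|}E[\mu^2\mid Z=z]^{1/2}$. By Hölder's inequality, (4) is $O(r^{K+1})$ for this $k$.

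**Step 3: the limit law.** Let $g=k/\hat\pi^{K+1}$, with $k=\hat k$ in the first construction. The summands of $\hat\tau$ formed with this $k$ have bounded third moments. Their variance is at least $B^{-1}E[\pi g^2]\ge B^{-1}(E[\pi g])^2$. Applying the bias bound to $\mu\equiv1$ shows that $E[\pi g]\to1$. Under Assumption 2, (9) now follows from Lyapunov's theorem, conditionally on $I_2$.

Under Assumption 3, estimator (3) equals $\operatorname{tr}(\hat H^{-1}\bar M)$, where $\bar M$ is the average over $i\in I_3$ and $j\in I_2$ of
$$
M_{ij}=J_je^{\hat\omega(Z_i)V_j}h_0(V_j)\,h(V_i)'\,J_iW_iY_i/\hat\pi(X_i)^{K+1}.
$$
This two-sample kernel has fixed dimension and bounded third moment. Write $M=EM_{ij}$. The Hoeffding decomposition and the delta method give
$$
\operatorname{tr}(\hat H^{-1}\bar M)-\operatorname{tr}(H^{-1}M)=(\hat E_3-E)[WYg]+\hat E_2\varphi+O_P(n^{-1}),
$$
where
$$
\varphi_j=\operatorname{tr}\big(H^{-1}E[M_{ij}\mid X_j]\big)-\operatorname{tr}\big(H^{-1}J_jh(V_j)h(V_j)'H^{-1}M\big)
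$$
has mean zero. By Step 2, $\operatorname{tr}(H^{-1}M)=EY(1)+o(n^{-1/2})$.

Subtract the same expansion for the other arm. The two averages are independent, so Lyapunov's theorem applies. The estimated summands and the $\hat\varphi_j$ are obtained from these formulas by substituting $\hat H$, $\bar M$, and the row and column averages of $M_{ij}$. Those averages have mean squared error $O(1/N)$, so $\hat\sigma^2$ is ratio consistent. ∎

### A.3 Proof of Corollary 2

By Lemma 6(i), the logistic fit has $\ell_2$-error $O_P(n^{-\delta/4})$. For linear forms in a regular design, $L_{4K+4}$-norms are at most $C$ times the norm of the coefficient. Since $(K+1)\delta/4>1/2$, case (b) follows from Theorem 1.

For (a), put $\epsilon^2=1/(4LB^2)$. If some $|\hat\theta_j|\ge\epsilon$, use $X_j$ as the anchor, with $\omega=\hat\omega=0$. Otherwise, fill $L$ groups in turn, closing each when the squared norm of $\hat\theta$ on it first reaches $\epsilon^2$. Put the remaining coordinates in the last group. This is possible because $\|\hat\theta\|_2^2\ge2L\epsilon^2$ with probability tending to one. Consistency of $\hat\theta$ then gives Assumption 3 or 2, with a larger constant.

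For (c), we estimate $\gamma$ by the pairwise conditioning of Liang and Qin (2000). Divide $I_1$ into disjoint pairs $(V,Z),(V^*,Z^*)$. Given $Z$, $Z^*$ and the unordered pair $\{V,V^*\}$, the event $V>V^*$ has probability $\Lambda(\gamma'\tilde Z)$, where $\tilde Z=|V-V^*|(Z-Z^*)$. This vector is sub-Gaussian. Since $\operatorname{Var}(V\mid Z)\ge ce^{-2|\omega(Z)|}$, Hölder's inequality gives $E(u'\tilde Z)^2\ge c$ for unit $u$. Lemma 6(i) yields $\|\hat\gamma-\gamma\|_2=O_P(n^{-\delta/4})$, and Theorem 1 applies. ∎

### A.4 Proof of Theorem 3

Put $\bar\eta=E\eta$ and $\kappa^2=\operatorname{Var}\eta$. Integration by parts gives $\operatorname{Cov}(t,W)=\rho\,E\dot\Lambda(\eta)$, where $c\le E\dot\Lambda(\eta)\le1/4$. The four sample covariances on $I_2$ have error $O_P(n^{-1/2})$. So, with probability tending to one, either the whole line is reported or $|\rho|\ge\rho_0$.

**Step 1: inference when $|\rho|\ge\rho_0$.** Condition on $I_1$ and $I_2$. The $\xi_j$ are bounded, and $(\bar\eta,\kappa)$ lies in a compact subset of $\mathbb R\times(0,\infty)$ that depends on $B$ and $\rho_0$. We show that the matrix $D=E[(\phi,\,t\phi,\,\dot\phi)\mid W=1]$ of system (7) has a bounded inverse. The other arm follows by changing the sign of $\eta$.

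Let $f(x)=\log\bar\Lambda(x,\kappa^2)$. The cumulant generating function of $t$ given $W=1$ is
$$
\psi(\lambda)=\lambda Et+\tfrac12\lambda^2\operatorname{Var}t+f(\bar\eta+\lambda\rho)-f(\bar\eta).
$$
The rows of $D$ are
$$
(1,\ \dot\psi(0),\ 0),\qquad(\dot\psi(0),\ \ddot\psi(0)+\dot\psi(0)^2,\ 1),\qquad e^{\psi(\lambda)}(1,\ \dot\psi(\lambda),\ \lambda).
$$
Therefore
$$
\det D=e^{\psi(\lambda)}\rho\,\big[\lambda\rho\ddot f(\bar\eta)-\dot f(\bar\eta+\lambda\rho)+\dot f(\bar\eta)\big].
$$
Let $\Xi$ have density proportional to $\Lambda(y)e^{-(y-x)^2/(2\kappa^2)}$. Then
$$
\dot f(x)=E[1-\Lambda(\Xi)]\in(0,1),\qquad \ddot f(x)=\kappa^{-2}\operatorname{Cov}(1-\Lambda(\Xi),\Xi)<0.
$$
By compactness, $\ddot f(\bar\eta)\le-c_0$ for some $c_0>0$. With $\lambda=2/(c_0\rho_0)$, the bracket has absolute value at least $1$. The entries of $D$ are bounded, so its inverse is bounded.

The estimator is thus a smooth function of finitely many averages with bounded moments. It is centered at the truth by (7). Its influence function in arm $w$ is
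$$
1_w\{g(t)(Y-\xi_1-\xi_2t)-\xi_3\dot g(t)\}+\xi_2(t-Et),
$$
where $g$ solves the population version of (8). The difference between the arms has variance at least $B^{-1}E[Wg^2]\ge B^{-1}$. Lyapunov's theorem and the law of large numbers give (9). This proves (a).

**Step 2: some candidate succeeds.** It suffices to find a candidate with $|\rho|\ge c$ with probability tending to one, where $c$ depends only on $B$, and then to take $\rho_0$ small. Under (i) and (ii), Lemma 6(i) shows that $\hat\theta$ or $\hat\beta_w$ is consistent. The corresponding candidate has $|\rho|\ge B^{-2}-o_P(1)$.

Under (iii), write $X-EX=\Sigma\theta(\eta-\bar\eta)/\kappa^2+X^\perp$, where $X^\perp$ is independent of $(\eta,W)$. The sample covariance of $X$ with $W$ is then
$$
\{E\dot\Lambda(\eta)+o_P(1)\}\Sigma\theta+\Upsilon.
$$
Given the treatments, $\Upsilon$ is centered Gaussian with covariance at most $\Sigma/N$. Since $p\le Bn$, its norm is at most $C$ with probability tending to one. Also $\Upsilon'\Sigma\theta=o_P(1)$. This candidate therefore has $\rho\ge c$. ∎

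### A.5 Proof of Theorem 4

In each case we use Lemma 7 to construct two mixtures whose total variation distance tends to zero and whose values of $\tau$ differ by at least $2\Delta$. Le Cam's two-point inequality then gives the claim.

**(a)** Let $X\sim N(0,I)$, $U=u'X$ and $\pi=\Lambda(U)$. Let $\tilde U$ be an independent variable with the law of $U$ given $W=1$. Its mean $m_0$ is positive. For $j=1,2$, set
$$
Y(0)=G,\qquad Y(1)=jU+(3-j)\tilde U+G.
$$
Then $\beta_1'\Sigma\theta=j$ and $\tau=(3-j)m_0$. Given $W=1$, the variables $U$ and $\tilde U$ are independent and identically distributed. So the law of $O=(W,Y)$, and hence $P_\varnothing$, does not depend on $j$.

We check that $\chi^2$ is finite. Adding independent noise to $Y$ cannot increase it, so we may drop $\tilde U$. On $W=0$ we have $\ell\le2$. On $W=1$, the joint density of $(W,Y)$ is at least $c\exp\{-y^2/(2j^2+2)-|y|\}$. This arm therefore contributes at most
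$$
C\int\exp\Big\{-\frac{y^2}{2j^2+1}+\frac{y^2}{2j^2+2}+|y|\Big\}\,dy<\infty .
$$
Lemma 7 applies to both values of $j$ when $u$ has $\lceil Cn/\log p\rceil$ nonzero entries.

**(b)** Put $\zeta^2=c_1s\log p/n$ for a small constant $c_1$. Let $X\sim N(0,I)$, $U=u'X$ and $\pi=\Lambda(\zeta U)$. Set
$$
Y(0)=Y(1)=\zeta U+(1-\zeta^2)^{1/2}G, \tag{14}
$$
so that $\tau=0$. Lemmas 7 and 8 apply. The law $P_\varnothing$ also belongs to $\mathcal P_s$, with all slopes zero and $Y(w)$ distributed as $Y$ given $W=w$. Its treatment effect is $4\zeta^2E\dot\Lambda(\zeta U)\ge c\zeta^2$.

**(c)** Let $V$ be uniform on $[-1,1]$, and let $P(W=1\mid V)=\Lambda(V)$. Given $(V,W)$, let $Z\sim N(\zeta Wu,I)$, where $u$ has $s-1$ nonzero entries and $\zeta$ is as in (b). The design $(V,Z)$ is regular. Bayes' rule gives $\eta=V+\zeta u'Z-\zeta^2/2$. Use the outcomes (14) with $U=u'Z$, so that $\tau=0$.

Given $(V,W)$, the law of $Y$ is $N(\zeta^2W,1)$. So $P_\varnothing$ belongs to the class and has $\tau=\zeta^2$. Given $O=(V,W,Y)$, the variable $U$ is normal with mean $\zeta W+\zeta(Y-\zeta^2W)$ and variance $1-\zeta^2$. Thus (11) holds, and Lemma 7 applies. ∎

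### A.6 Proof of Theorem 5

The functions $1,\eta,1-\pi_w$ are linearly independent. The minimizer under (10) is therefore unique and has the form
$$
g_w=\gamma_{w1}+\gamma_{w2}\eta+\gamma_{w3}(1-\pi_w),
$$
with minimum value $\gamma_{w1}+\gamma_{w2}\bar\eta$. With two constraints the same holds, with $\gamma_{w3}=0$. Integration by parts gives
$$
E[\pi_w\dot g]=\kappa^{-2}E[\pi_wg\,(\eta-\bar\eta)]-\iota_wE[\pi_w(1-\pi_w)g].
$$
So, given the first two constraints, the third is equivalent to $E[\pi_w\dot g]=0$.

The two-constraint minimizer is affine in $\eta$. Its slope is nonzero because $E[\pi_w(\eta-\bar\eta)]\ne0$. It thus violates the third constraint, and $\mathcal V_2<\mathcal V_3$.

**Step 1: upper bounds.** Split the sample in half. Compute the pilots $\hat\eta$ and $\hat\mu_w$ on one half; they are consistent by Lemma 6(i). On the other half, with average $\hat E$, solve (8) for $t=\hat\eta(X)$ and $\phi=(1,t,\Lambda(-\iota_wt))'$. Estimate $EY(w)$ by
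$$
\hat E\hat\mu_w+\hat E[1_w\hat g\,(Y-\hat\mu_w)].
$$
The equations for the coefficients of $\hat g$ converge to a system equivalent to (10). Its Gram matrix is uniformly nonsingular, by compactness in $(\bar\eta,\kappa)$. So these coefficients converge to those of $g_w$.

Identity (7) applies to the response $Y-\hat\mu_w(X)$. The corresponding $\xi_j$ are $o_P(1)$, and $\xi_1+\xi_2Et=E[\mu_w-\hat\mu_w]$. By (8), the estimate equals
$$
\hat E\hat\mu_w+\xi_1+\xi_2\hat Et+\hat E\big[1_w\{\hat g\,(Y-\hat\mu_w-\xi_1-\xi_2t)-\xi_3\dot{\hat g}\}\big].
$$
The last term is a linear combination of averages of centered variables. These variables converge in $L_2$ to the entries of $1_w\phi(\eta)\varepsilon_w$. The estimation error is therefore
$$
(\hat E-E)[\mu_w+1_wg_w\varepsilon_w]+o_P(n^{-1/2}).
$$
Exchanging the halves and averaging gives asymptotic variance $\mathcal V_3$ for $\tau$. This proves the last assertion of the theorem, and the upper bound for $s\ll n/\log p$.

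For $s\ll\sqrt n/\log p$, use the pilots of Lemma 6(ii), take $\phi=(1,t)'$, and impose only the first two equations of (8). The expansion gains the term $\xi_3\hat E[1_w\dot{\hat g}]$. Since $\mu_w-\hat\mu_w-\xi_2t$ is uncorrelated with $\eta$,
$$
\xi_3=\operatorname{Cov}(\mu_w-\hat\mu_w-\xi_2t,\ t-\eta)=O_P(s\log p/n)=o_P(n^{-1/2}).
$$
The asymptotic variance is now $\mathcal V_2$.

**Step 2: lower bounds.** We use the local asymptotic minimax theorem (van der Vaart and Wellner, 1996, Theorem 3.11.5) in the following form. Suppose that
$$
\log(dP_{n,a}/dP_{n,0})=aS_n-a^2\mathcal V/2+o_P(1),\qquad S_n\Rightarrow N(0,\mathcal V),
$$
under $P_{n,0}$, and that $\sqrt n(\tau_{n,a}-\tau_{n,0})\to a\mathcal V$. Then every sequence of estimators satisfies
$$
\sup_{A\text{ finite}}\liminf_n\max_{a\in A}P_{n,a}(\sqrt n|\hat\tau-\tau_{n,a}|>x)\ge P(|N(0,\mathcal V)|>x).
$$

Suppose $s\gg\sqrt n/\log p$. Choose $\zeta$ with $n^{-1/2}\ll\zeta^2\ll\min(\delta_n^2,\,s\log p/n)$, and put $b=a/\sqrt n$. Write $X=(X^0,Z)$, where $X^0$ holds the first $p_0$ covariates. Let $U=u'Z$, where $u$ has $\lfloor s/2\rfloor$ nonzero entries. Shift the mean of $X^0$ by $b\Sigma(\beta_1-\beta_0)$, and use the model of Lemma 8 with
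$$
m_w=\mu_w+b\,\iota_w\sigma_w^2(\gamma_{w1}+\gamma_{w2}\eta),\qquad \lambda_w=b\,\sigma_w^2\gamma_{w3}/\zeta .
$$
Here $\mu_w$, $\eta$ and the $\gamma_{wj}$ are those of $P^0$. Since $\lambda_w=o(\zeta)$, these laws lie in $\mathcal N_n$ for large $n$. Their treatment effect is $\tau(P^0)+b\mathcal V_3+O(b^2)$, whatever $u$ is.

We have $n\chi^2\le Cn\zeta^2=o(s\log p)$. By Lemma 7, averaging over $u$ reduces the experiment, up to vanishing total variation, to observing $O=(X^0,W,Y)$ and independent noise. By (12), the log density of $O$ is, up to a constant, the sum of the Gaussian log density of $X^0$ and
$$
-\frac{y^2}{2\sigma_W^2}+\log\bar\Lambda\big(\iota_W\eta+b\,\iota_W\gamma_{W3}\,y,\ \zeta^2-b^2\sigma_W^2\gamma_{W3}^2\big),\qquad y=Y-m_W(X^0).
$$
Its first three derivatives in $b$ are bounded by a fixed polynomial in $(X^0,Y)$, uniformly in $n$. As $\zeta\to0$, the score at $b=0$ converges to
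$$
(\beta_1-\beta_0)'(X^0-EX^0)+\iota_W\,g_W(\eta)\,y,
$$
whose variance under $P^0$ is $\mathcal V_3$. A third-order Taylor expansion, the information identity and Lyapunov's theorem give the required likelihood expansion with $\mathcal V=\mathcal V_3$.

For $\mathcal V_2$, use the same submodel with the two-constraint minimizers and $\zeta=\lambda_w=0$. No hidden variable is needed. ∎
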